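\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ee}{\mathrm{e}}
\begin{document}

\title{The existence of nonlinearly stable BGK waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guo and Lin constructed small BGK waves of the 1D Vlasov-Poisson system which are spectrally stable. We prove that such waves, with compactly supported profiles of Gevrey index $\sigma<3$, are nonlinearly asymptotically stable under Gevrey perturbations of the untrapped particles. The solution stays close to a translate of the wave for all time, and its electric field converges to that of a nearby traveling BGK wave faster than any power of $t$. For $\sigma\le2$ the same holds at any amplitude under a Penrose type condition. We also show that the conclusion fails if the trapped particles are perturbed.
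\end{abstract}

\section{Introduction}

A collisionless plasma on a circle of length $P$ is governed by the Vlasov-Poisson (VP) system
\begin{equation}
\partial_tf+v\partial_xf+\iota E\partial_vf=0,\qquad E_x=\rho=n_0+\int\iota f\,dv,\qquad\int E\,dx=0. \label{vp}
\end{equation}
We treat two cases together. For two species, $f=(f_+,f_-)$, the charge is $\iota=\pm1$, $n_0=0$, and integrals in $v$ include the sum over species. For a fixed ion background, $\iota=-1$ and $n_0>0$. The BGK waves \cite{bgk} are the steady states
\[
f^*=\mu_{\iota,\pm}(e^*)\ \text{ for }\pm v>0,\qquad e^*=\frac{v^2}2+\iota\beta(x),
\]
where $\beta$ is a nonconstant $P$-periodic solution of
\begin{equation}
-\beta_{xx}=\rho^*=n_0+\int\iota f^*dv\equiv h(\beta). \label{ode}
\end{equation}
We call the wave \emph{flat} if, for each species, there are numbers $\max(\iota\beta)<e_0<e_1$ such that $\mu_{\iota,+}$ and $\mu_{\iota,-}$ equal the same constant on $(-\infty,e_0]$ and vanish on $[e_1,\infty)$. Denote
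\[
\Sigma=\{e_0\le e^*\le e_1\},\qquad\gamma=\min_\iota\frac{e_0-\max(\iota\beta)}{e_0-\min(\iota\beta)}\in(0,1).
\]
The set $\Sigma$ consists of untrapped orbits. A function belongs to the Gevrey class $G^\sigma$ if its derivatives of order $n$ are bounded by $C^{n+1}n!^\sigma$. If $h(0)=0$ and $h'(0)=k_0^2>0$, then $0$ is a center of (\ref{ode}). It is surrounded by \emph{small} BGK waves, whose minimal periods tend to $2\pi/k_0$.

Since BGK waves appear as final states in simulations, some of them should be stable. Instability under perturbations of a multiple period was proved in \cite{gs,lin1,lin2}. For perturbations of the same period, the first stable waves are due to Guo and Lin \cite{gl}. They showed that small waves with generic uneven, Penrose stable profiles, constant near zero energy, are spectrally stable. The later results also concern the linearized equation. Bian, Grenier, Huang and Pausader \cite{bghp} decided the linear stability of small waves with generic non-flat profiles. Linear damping for monotone profiles, held by an inhomogeneous background charge, was proved in \cite{despres,hm,weder}.

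For the nonlinear equation, Landau damping holds near Penrose stable homogeneous states, in $G^\sigma$ with $\sigma\le3$ \cite{mv,bmm,ipww}. The closest results in an inhomogeneous setting are those of Chaturvedi and Luk \cite{cl} for an external Kepler potential, and of Faou, Rousset and Seetohul \cite{frs} for the HMF model. Both hold on long but finite time intervals. We know of no earlier proof of nonlinear stability for a periodic BGK wave.

Our first result shows that a linear condition suffices for flat waves of any amplitude. With $D=v\partial_x-\iota\beta_x\partial_v$, define the charge operator of \cite{gl} and its determinant on $L^2_0$, the $L^2$ functions of mean zero:
\begin{equation}
\varrho(\lambda)\psi=\int\mu'(e^*)(\lambda+D)^{-1}D\psi\,dv,\qquad\Delta(\lambda)=\det\big(I+\partial_x^{-2}\varrho(\lambda)\big). \label{det}
\end{equation}
By Lemma \ref{linear}, $\Delta$ extends continuously to $\operatorname{Re}\lambda\ge0$ and analytically to a neighborhood of $0$, where it vanishes at least to second order. The Penrose condition is that there are no further zeros:
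\begin{equation}
\lambda^{-2}\Delta(\lambda)\ne0\quad\text{for }\operatorname{Re}\lambda\ge0. \label{penrose}
\end{equation}

\begin{theorem}
\label{main}(Any amplitude) Let $f^*$ be a flat BGK wave with profiles in $G^\sigma$, $1<\sigma<2+\gamma$, which satisfies (\ref{penrose}). For any $\Lambda,\eta>0$ there is $\delta_0>0$ with the following property. Let $f^{in}\ge0$ be $P$-periodic, with zero total charge, and
\begin{equation}
|\partial^\alpha f^{in}|\le\Lambda^{|\alpha|+1}|\alpha|!^\sigma,\quad\operatorname{supp}(f^{in}-f^*)\subset\Sigma,\quad\|f^{in}-f^*\|_\infty\le\delta_0. \label{data}
\end{equation}
Let $f$ solve (\ref{vp}) with $f(0)=f^{in}$. Then there are $c,x_0\in\mathbf R$ and a smooth flat BGK wave $(f^\infty,E^\infty,\rho^\infty)$ such that $\tilde f(t,x,v)=f(t,x+x_0+ct,v+c)$, its field $\tilde E$ and its charge $\tilde\rho$ satisfy:

(i) (Stability) For all $t\ge0$,
\[
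|c|+|x_0|+\|\tilde f(t)-f^*\|_\infty+\|\rho^\infty-\rho^*\|_\infty+(1+t)^5\|\tilde\rho(t)-\rho^\infty\|_\infty\le\eta.
\]

(ii) (Damping) Let $\Phi_t$ be the particle flow of $E^\infty$. There is a smooth $f^{sc}$ such that, for every $N$,
\[
\|\tilde E(t)-E^\infty\|_{C^1}+\|\tilde f(t)-f^{sc}\circ\Phi_{-t}\|_\infty=O(t^{-N}),
\]
and $\tilde f(t)\rightharpoonup f^\infty$ as $t\to\infty$.
\end{theorem}

Next, we verify (\ref{penrose}) for waves of the type found in \cite{gl}.

\begin{theorem}
\label{small}(Small waves) Let $1<\sigma<3$ and $0<e_0<e_1$. Let $\mu_{\iota,\pm}\in G^\sigma$ be nonnegative and vanish on $[e_1,\infty)$, with $\mu_{\iota,+}=\mu_{\iota,-}$ constant on $(-\infty,e_0]$, and assume $h(0)=0$. Define
\[
f_0(v)=\sum_\iota\mu_{\iota,\pm}\Big(\frac{v^2}2\Big)\ \ (\pm v\ge0),\qquad Z(w)=\int\frac{f_0'(v)}{v-w}dv\ \ (\operatorname{Im}w>0),
\]
and extend $Z$ continuously to the real axis. Assume
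\begin{equation}
\begin{gathered}
Z(0)=k_0^2>0,\qquad Z'(0)\ne0,\\
Z(w)\notin\{k_0^2,4k_0^2,9k_0^2,\dots\}\quad\text{for }\operatorname{Im}w\ge0,\ w\ne0.
\end{gathered} \label{homog}
\end{equation}
Then all sufficiently small BGK waves satisfy the hypotheses of Theorem \ref{main}, with $P$ their minimal period. In particular, they are nonlinearly asymptotically stable.
\end{theorem}

The first two conditions in (\ref{homog}) are the bifurcation and non-degeneracy conditions of \cite{gl}. The third plays the role of their Penrose conditions: $0$ is the only eigenvalue of the homogeneous state. Examples are given in the last section.

One would like to drop the support condition in (\ref{data}). This is impossible.

\begin{theorem}
\label{trapped}(Trapped perturbations) Let $f^*$ be a flat BGK wave with profiles in $G^\sigma$, $\sigma>1$. There are $\eta>0$ and a compactly supported $g\in G^\sigma$ such that, for all small $\delta>0$, the datum $f^*+\delta g$ is nonnegative, has zero total charge, and its solution violates (i) of Theorem \ref{main} for every $c,x_0$ and every smooth $\rho^\infty$.
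\end{theorem}

We do not know whether orbital stability alone persists for such data.

We close with the ideas of the proof. In action-angle variables the nonlinearity loses its convolution structure (see \cite{frs}), on which the homogeneous theory relies. Three ingredients replace it.

The first is to measure Gevrey regularity of the field in the scaling derivative $t\partial_t$. This derivative commutes with the Poisson equation, and on untrapped orbits it lifts to a vector field which almost commutes with the flow. The second is to let the Gevrey radius decay like a power of $t$. Derivatives of order $n\ge t^{0.9}$ are then controlled by Amp\`ere's law. For smaller $n$, the echoes are controlled by non-stationary phase and velocity averaging. The third is a moving frame, defined by a linear feedback, which removes the double zero of $\Delta$.

We borrow several ideas. The analyticity at $\lambda=0$ due to flatness, and the counting of zeros for small waves, come from \cite{gl}. The double zero due to translations and boosts is discussed in \cite{bghp,bghp2}. Absorbing echoes by a decreasing radius goes back to \cite{mv,bmm}. Commuting vector fields in action-angle variables are used in \cite{cl}, and a similar support condition is used for the Euler equation in \cite{ij}.

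\section{Moving Frame and Action-Angle Variables}

The scaling $(t,x,f,n_0)\to(kt,kx,k^{-2}f,k^{-2}n_0)$ preserves (\ref{vp}), (\ref{penrose}) and $\gamma$, so we take $P=2\pi$. We prescribe the data at a large time $t_*$, which is fixed in Lemma \ref{all}. Differential inequalities for maxima are meant for upper Dini derivatives.

\medskip
\textbf{The moving frame:} Let $\zeta=-\rho^*_x/\|\rho^*_x\|_{L^2}^2$, so that
\begin{equation}
\int\zeta=\int\zeta\rho^*=0,\qquad\int\zeta'\rho^*=1. \label{zeta}
\end{equation}
Solve $\xi'=\int\zeta(x-\xi)\rho(t,x)dx$ with $\xi(t_*)=0$, and from now on write $f$ for $f(t,x+\xi,v+\xi')$. Then $\xi'=q[f]$, where $q[g]=\iint\iota\zeta g$, and
\begin{equation}
\partial_tf+v\partial_xf+(\iota E+m)\partial_vf=0,\qquad m=-\xi''=-\iint\iota\zeta'vf. \label{frame}
\end{equation}
Let $\mathfrak m=\iint f$ be the mass and $\Pi[g]=\iint vg+\mathfrak mq[g]$. Since $\frac d{dt}\iint vf=\mathfrak mm$, the quantity $\Pi[f]$ is conserved. Define
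\[
\mathcal Lg=\Big(\partial_x^{-1}\int\iota g\,dv-\Pi[g]\zeta',\ -q[g],\ -\iint\iota\zeta'vg\Big)\in L^2_0\times\mathbf C^2,
\]
where $\partial_x^{-1}$ is the mean zero primitive of the mean zero part. If $p$ is any primitive of $m$, then
\begin{equation}
(E,p,m)-\mathcal Lf\quad\text{is independent of }t. \label{law}
\end{equation}
The norm of $\mathcal Lg$ is bounded by the $H^{-1}$ norms of the moments $\int g\,dv$ and $\int vg\,dv$ of each species.

\begin{lemma}
\label{local}Let $T_0>t_*$ and $\delta_0\le1$. On $[t_*,T_0]$, the solutions with data (\ref{data}) are uniformly bounded in $G^\sigma$ as functions of $(t,x,v)$. They tend to $f^*$ in $C^\infty$ as $\delta_0\to0$.
\end{lemma}

\begin{proof}
The field is bounded in terms of the mass. Hence the velocity support, $\rho$, $m$ and then $\nabla f$ are bounded, as in the classical proof of global existence. Let $a_n(t)$ be the maximum of the $(x,v)$-derivatives of $f$ of order $n$. Since $|\partial_x^jE|\le Ca_j$ for $j\ge1$,
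\[
a_n'\le C\sum_{j=1}^n\binom nja_ja_k,\qquad k=n-j+1.
\]
The terms $j=1,n$ are $O(na_n)$. Suppose $a_k\le b_k=\Lambda_1(t)^{k-1}k!^\sigma k^{-2}$ for $2\le k<n$. Then the other terms add up to $O(nb_n)$, because $\binom nj=k\,n!/(j!k!)$ and $j!k!\le n!$. So $a_n\le b_n$ for all $n\ge2$ if $\Lambda_1=C_0\ee^{C_0t}$ with $C_0$ large. Expressing $\partial_tf$ by (\ref{frame}), the Leibniz rule and induction on $k$ now give
\[
|\partial_t^k\partial^\alpha_{x,v}f|\le C_2^kC_1^{|\alpha|+1}(k+|\alpha|)!^\sigma(k+|\alpha|+1)^{-2},\qquad C_2\gg C_1.
\]
The convergence follows from compactness and uniqueness, since $f^*$ gives $\xi\equiv0$.
\end{proof}

\textbf{The weights:} Since $\sigma<2+\gamma$, we can fix $\vartheta\in(1-\gamma,1)$, $\nu\in[\frac52,3)$ and an irrational $\kappa\in(0,10^{-3})$ with
\begin{equation}
\nu-\vartheta>\max(\sigma,2),\qquad(\nu-1)(\tfrac12+4\kappa)+3\kappa\le1-2\kappa. \label{param}
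\end{equation}
For $t\ge1$ define
\[
L_j(t)=j^\nu t^\kappa\min(1,t/j)^\vartheta,\qquad A_n(t)=\prod_{j=1}^nL_j(t)^{-1},\qquad A_0=1.
\]
The sequence $L_j/j^{\nu-\vartheta}$ is nondecreasing and starts at $t^\kappa$. Hence
\begin{equation}
A_n\le\binom nj^{-2}A_jA_{n-j},\qquad n!^{-\nu}\le t^{\kappa n}A_n\le n!^{\vartheta-\nu}, \label{A}
\end{equation}
and $t^{\kappa n}A_n=n!^{-\nu}$ when $n\le t$. With $S=t\partial_t$, we measure the field by
\[
\mathcal E(t)=|m(t)|+\sup_{n\ge1}A_n(t)\big(\|S^nE(t)\|_\infty+|S^nm(t)|\big).
\]
The main estimate says that decay of $\mathcal E$ improves itself.

\begin{proposition}
\label{improve}Under the hypotheses of Theorem \ref{main}, there are $t_*$ and $\delta_1\in(0,1]$ such that the following holds for $\delta,\delta_0\le\delta_1$, any $B>0$ and any rational $M\ge1000$. If
\begin{equation}
\mathcal E(t)\le\min(\delta t^{-1000},Bt^{-M})\quad\text{on }[t_*,T], \label{boot}
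\end{equation}
then $\mathcal E(t)\le Ct^{-M-1/10}$ on $[t_*,T]$. Here $C$ depends only on $f^*,\sigma,\Lambda,M,B$.
\end{proposition}

We assume (\ref{boot}) until the end of Section \ref{sfield}. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ have the same dependence as this $C$. In particular they do not depend on $T$, or on the order $n$ of differentiation.

\medskip
\textbf{Action-angle variables:} We freeze the potential at time $T$. Let $-\beta_T'=E(T)$, where $\beta_T$ has the same mean as $\beta$, and set
\[
W=\iota\beta_T,\quad e=\frac{v^2}2+W,\quad D=v\partial_x-W'\partial_v,\quad\phi=\iota(E-E(T))+m.
\]
Then $(\partial_t+D)f=-\phi\partial_vf$. By (\ref{boot}), and integration of $\partial_tE$ from $t$ to $T$,
\begin{equation}
|\phi|\lesssim t^{\kappa-M},\qquad A_n|S^n\phi|\lesssim t^{-M}\ (n\ge1),\qquad|\phi|+|S\phi|\le3\delta t^{-999}. \label{phi}
\end{equation}
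Along particle trajectories $\dot e=\phi v$. So $e$ changes by $O(\delta)$ on the support of $f$, and
\begin{equation}
|\beta_T-\beta|+|f-\mu(e)|\le C(\delta+\delta_0), \label{close}
\end{equation}
with $C$ independent of $M,B$. For each species, fix an interval $J$ slightly larger than $[e_0,e_1]$. For small $\delta_1$, we have $f=\mu(e)$ unless $e$ lies in a fixed compact subset of the interior of $J$. Hence $W$ is bounded in $C^2$. Moreover, on $J$,
\begin{equation}
e-\max W\ge(1-\vartheta)(e-\min W)\gtrsim1. \label{ratio}
\end{equation}

We work on one component of $\{e\in J\}$, that is, with one species and one sign of $v$. Sums over components are understood. Let $\langle\cdot\rangle$ be the average in $x$, and
\[
V=\pm\sqrt{2(e-W(x))},\qquad u=\langle V^{-1}\rangle^{-1},\qquad u'=\frac{du}{de}=u^2\langle V^{-3}\rangle\ne0.
\]
We label the orbits by their frequency $u$. For $x\in\mathbf R$, define
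\[
\theta(x,u)=\int_0^x\frac u{V(x',u)}dx',\qquad b=-\theta_u,\qquad y=\theta-ut.
\]
The functions $\theta-x$ and $b$ are periodic in $x$. The \emph{free trajectories}, that is, the characteristics of $\partial_t+D$, are the curves on which $y$ and $u$ are constant. By (\ref{ratio}),
\begin{equation}
-Db=1-\frac{uV_u}V=1-\frac{\langle V^{-1}\rangle}{V^2\langle V^{-3}\rangle}\le1-\frac{\min_xV^2}{\max_xV^2}\le\vartheta. \label{twist}
\end{equation}

We use two systems of coordinates. The derivatives $\partial_y,\partial_u$ always refer to $(x,y,u)$, and we put $\Gamma=-u\partial_u$. In the coordinates $(\log t,x,y)$, the derivatives in $\log t$ and in $y$ are
\[
S=\frac t{t+b}\Gamma,\qquad R=\partial_y-\frac1{t+b}\partial_u.
\]
They commute. On functions of $(t,x)$ we have $S=t\partial_t$ and $R=0$. Write $Y^\alpha=S^{\alpha_1}R^{\alpha_2}$. The derivative in $u$ at fixed $(t,x)$ is
\[
d_u=\partial_u-(t+b)\partial_y=-(t+b)R.
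\]
In the two systems, the Vlasov equation reads
\begin{align}
&\partial_xf=-\phi u'd_uf, \label{eq1}\\
&\partial_xf+USf+\phi QRf=0,\qquad U=\frac1{tV},\quad Q=-(t+b)u'. \label{eq2}
\end{align}

A \emph{symbol} is a real function $a(t,x,u)$, periodic in $x$, such that $a,a_x,a_{xx}$ extend to bounded analytic functions of $(\log t,u)$ in a complex neighborhood of fixed width. Its norm $\|a\|$ is their supremum. The width will be reduced finitely many times. For instance $V^{\pm1},b,u',t^{-1},tU,Q/t$ are symbols, with norms depending only on the wave once $t_*$ is large. By the implicit function theorem, the change of variables $(\log t,y)\leftrightarrow(u,y)$ at fixed $x$ is analytic on polydiscs of fixed radius. So for a symbol $a$ and $i\in\{0,\pm1\}$,
\begin{equation}
|Y^\alpha(t^ia)|\le C^{|\alpha|+1}|\alpha|!\,t^i\|a\|. \label{symb}
\end{equation}

\begin{lemma}
\label{convert}(i) Let $a$ be a symbol with $\|a\|\lesssim1$, and let $i\in\{0,\pm1\}$. In the region $t\ge n$, for any smooth $k$,
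\[
\Gamma^n(t^iak)=t^i\sum_{j=0}^na_{n,j}S^{n-j}k,\qquad\|a_{n,j}\|\le C^{j+1}\frac{n!}{(n-j)!},
\]
where the $a_{n,j}$ are symbols. The same holds with $S$ and $\Gamma$ exchanged.

(ii) If $k$ is supported in the interior of $\{e\in J\}$, then for $t\ge n$ and $i=0,1$,
\[
S^n\int v^ik\,dv=\sum_{j=0}^n\int a_{n,j}\Gamma^{n-j}k\,du,
\]
with symbols obeying the same bound.

(iii) If $H(y,u)$ has the same support property, and is periodic with mean zero in $y$, then for any $\mathcal A(u)$,
\[
\Big|\int H(\theta(x,u)-ut,u)\mathcal A(u)du\Big|\le C_Nt^{-N}\|H\|_{C^N}\|\mathcal A\|_{C^N}.
\]
\end{lemma}

\begin{proof}
(i) Since $t=(\theta(x,u)-y)/u$, the flow $\ee^{z\Gamma}$ sends $u$ to $u\ee^{-z}$ and $\log t$ to $\log t+z(1+\varpi(z)/t)$. Here $\varpi(z)$ is a symbol depending analytically on small $z$. By Taylor expansion of $k$ in $\log t$, $a_{n,j}$ is $n!/(n-j)!$ times the coefficient of $z^j$ in
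\[
t^{-i}\big((t^ia)\circ\ee^{z\Gamma}\big)\big(1+\varpi(z)/t\big)^{n-j}.
\]
This is a bounded symbol for $t\ge n$, so Cauchy's estimate applies. The inverse of $z\mapsto z(1+\varpi(z)/t)$ has the same form, which gives the second assertion.

(ii) Write the moment as $\int V^i|V_u|(t+b)^{-1}k\,dy$ and use (i).

(iii) Let $H=\partial_yH_1$, with $H_1$ of mean zero. Then $H=(\partial_uH_1-d_uH_1)/(t+b)$. Integrate the last term by parts, and repeat $N$ times.
\end{proof}

We also need a form of the velocity averaging lemma of \cite{glps}. For a function $g(y,u)$ periodic in $y$, let
\[
\Theta_ag(t,x)=\int a(t,x,u)\,g(\theta(x,u)-ut,u)\,du.
\]

\begin{lemma}
\label{average}Let $\|a\|\lesssim1$, and let $g=\sum_{|l|\ge l_0}g_l(u)\ee^{ily}$ with $2\le l_0\le\tau$. On the time interval $[t_*,\tau]$,
\[
\|\Theta_ag\|_{L^2_tL^2_x}+l_0\|\Theta_ag\|_{L^2_tH^{-1}_x}\lesssim l_0^{-1/2}(\log\tau)^2\|g\|_{L^2}.
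\]
\end{lemma}

\begin{proof}
First let $a$ be independent of $t$ and $C^1$ in $x$. Substituting $\omega=lu$,
\[
\Theta_ag=\int\ee^{-i\omega t}\sum_l|l|^{-1}g_l(\omega/l)\psi_l\,d\omega,\qquad\psi_l=a(x,\omega/l)\ee^{il\theta(x,\omega/l)}.
\]
For fixed $\omega$, only indices of one sign with $|l|\approx|\omega|$ occur. The phase of $\psi_l$ has $x$-derivative $\omega/V(x,\omega/l)$. The derivative of $1/V$ with respect to $1/u$ is $u^2V_u/V^2$, which is bounded below and bounded in $C^1_x$. So one integration by parts gives $|(\psi_l,\psi_{l'})|\lesssim(1+|l-l'|)^{-1}$. By Schur's test and Plancherel's theorem,
\[
\|\Theta_ag\|^2_{L^2_tL^2_x}\lesssim\sum_l\frac{\log|l|}{|l|}\|g_l\|_{L^2}^2.
\]
For general $a$, write $a(t)=a(\tau)-\int_t^\tau\partial_sa\,ds$. Since $\partial_sa=O(1/s)$ in $C^1_x$, this costs a factor $\log\tau$. Finally, let $g=\partial_y\tilde g$ with $\|\tilde g\|_{L^2}\le\|g\|_{L^2}/l_0$, and let $\tilde a=a/\theta_x$. Then $\Theta_ag=\partial_x\Theta_{\tilde a}\tilde g-\Theta_{\tilde a_x}\tilde g$, which gives the $H^{-1}$ bound.
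\end{proof}

\section{Linear Response}

Let $F$ be a smooth compactly supported steady state of $D$. We assume that on each component $F=F(e)$, with $F'$ supported in the interior of $J$, and that $F$ is locally constant elsewhere. For $\operatorname{Re}\lambda>0$, define an operator on $L^2_0\times\mathbf C^2$ by
\[
K(\lambda)(E,p,m)=\mathcal Lr,\qquad r=-(\lambda+D)^{-1}\big((\iota E+\lambda p)\partial_vF\big).
\]
Let $K_j=(-\lambda\partial_\lambda)^jK$. Define $\varrho$ and $\Delta$ by (\ref{det}), with $(W,F)$ in place of $(\iota\beta,\mu)$.

\begin{lemma}
\label{linear}(i) $K$ and $\Delta$ extend continuously to $\operatorname{Re}\lambda\ge0$, and analytically to a fixed disc about $0$. Locally uniformly in $\lambda$, they depend continuously on $(W,F,\mathfrak m)\in C^0\times C^3\times\mathbf R$. For $|\lambda|$ beyond a uniform bound, $\Delta\ne0$ and $(I-K)^{-1}$ is uniformly bounded. The assertions on $\Delta$ also hold near $W=0$ if $J\subset(0,\infty)$.

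(ii) Let $d\ge3$ be fixed and $\Omega\ge1$. Suppose $\|F\|_{C^l}\le C^{l+1}l!^\nu\Omega^{(l-d)_+}$ for all $l$. Then for $i\le d-3$ and $\operatorname{Re}\lambda\ge0$,
\[
\|\partial_\lambda^iK_j(\lambda)\|\le C_1^{j+1}j!^\nu\Omega^j,
\]
with $C_1$ independent of $j,\Omega$. For $j\ge1$ the same holds for $K_j/\lambda$.

(iii) For the BGK wave itself, $\det(I-K(\lambda))=(1+\lambda^{-1})^2\Delta(\lambda)$.
\end{lemma}

\begin{proof}
Proof of (i) and (ii): Let $c_0=\frac14\min|u|$. On each orbit $D=u\partial_\theta$. So $(\lambda+D)^{-1}$ is analytic and bounded for $|\lambda|<2c_0$ on functions of zero orbit average. Now $\partial_vF=vF'$, and $Ev$, $v-u$ and $D\psi$ have zero orbit average, while $(\lambda+D)^{-1}(\lambda pu)=pu$. Hence $K$ and $\varrho$ are analytic and bounded in this disc. Cauchy's estimates give (ii) for $|\lambda|\le c_0$.

Now let $|\lambda|\ge c_0$ and $\operatorname{Re}\lambda>0$. Let
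\begin{equation}
\mathcal T(x,\ell,e)=\int_0^\ell|V(x\mp\ell',e)|^{-1}d\ell' \label{travel}
\end{equation}
be the travel time over the distance $\ell$. Integrating along orbits, one component contributes to $\int v^ir\,dv$ the term
\[
\mp\int_0^\infty k(\lambda,x,\ell)(\iota E+\lambda p)(x\mp\ell)d\ell,\qquad k=\int F'(e)V^i|V|^{-1}\ee^{-\lambda\mathcal T}de.
\]
The functions $\mathcal T/\ell$ and $\ell/\mathcal T_e$ are analytic and bounded in $e$, uniformly in $x,\ell$. On the exponential, $\lambda\partial_\lambda$ acts as $(\mathcal T/\mathcal T_e)\partial_e$, and $-(\lambda\mathcal T_e)^{-1}\partial_e$ acts as the identity. We integrate by parts $j$ times with the first operator, and twice with the second if $|\lambda|\ell\ge1$. This gives
\[
|(\lambda\partial_\lambda)^jk|\le C^{j+1}j!^\nu\Omega^{(j+3-d)_+}(1+|\lambda|\ell)^{-2}.
\]
The last factor has integral $|\lambda|^{-1}$ in $\ell$. Since $\partial_\lambda^i$ is a combination of $\lambda^{-i}(\lambda\partial_\lambda)^l$ with $l\le i$, (ii) follows.

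For $j=0$ we used only $\|F\|_{C^3}$. The same argument applies to
\[
\varrho(\lambda)\psi=\int F'\big(\psi-\lambda(\lambda+D)^{-1}\psi\big)dv.
\]
So $\varrho$ is bounded on $L^2_0$, and $\partial_x^{-2}\varrho$ is of trace class. The continuity statements follow by dominated convergence for $|\lambda|\ge c_0$, and then by Vitali's theorem in the disc.

We have shown that the moments of $r$ are $O(|\lambda|^{-1}\|E\|+|p|)$. Since $\lambda\int r\,dv=-\partial_x\int vr\,dv$, the quantities $\partial_x^{-1}\int\iota r\,dv$ and $q[r]$ gain another factor $|\lambda|^{-1}$. Thus, up to $O(|\lambda|^{-1})$, $K$ only maps the $p$ component to the other two. Hence $K^2=O(|\lambda|^{-1})$, and $I-K$ is invertible for large $|\lambda|$. For $p=0$, the map $E\mapsto\partial_x^{-1}\int\iota r\,dv$ is $-\partial_x^{-1}\varrho\partial_x^{-1}$. Its norm tends to $0$, and $\Delta=\det(I+\partial_x^{-1}\varrho\partial_x^{-1})$. So $\Delta\ne0$ for large $|\lambda|$.

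Proof of (iii): By analyticity, we may take $\lambda$ large and real. We drop the $m$ component, on which $K$ does not depend. Let $K^0$ be $K$ without the term $-\Pi\zeta'$. The self-consistent response to $p=1$ is the rigid motion
\[
r=-\lambda^{-1}\partial_xf^*-\partial_vf^*,\qquad E=-\lambda^{-1}\rho^*.
\]
Indeed, $D\partial_xf^*=-\iota\rho^*\partial_vf^*$ and $D\partial_vf^*=-\partial_xf^*$. By (\ref{zeta}), $q[r]=\lambda^{-1}$. The Schur complement formula gives $\det(I-K^0)=(1+\lambda^{-1})\Delta$.

Next solve $(I-K^0)(E,p)=(-\zeta',0)$. For the corresponding $r$ we have $p=-q[r]$ and $E=E_r-\zeta'$, where $E_r=\partial_x^{-1}\int\iota r\,dv$. Multiplying the equation of $r$ by $v$ and integrating,
\[
\lambda\iint vr=\int(-\beta_xE_r'+E\rho^*)dx+\mathfrak m\lambda p=-1+\mathfrak m\lambda p.
\]
So $\Pi[r]=-\lambda^{-1}$. As $K-K^0$ has rank one, $\det(I-K)=(1-\Pi[r])\det(I-K^0)$.
\end{proof}

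Parts (i) and (iii) give at once:

\begin{corollary}
\label{invert}Assume (\ref{penrose}). If $(W,F,\mathfrak m)$ is close enough in $C^0\times C^3\times\mathbf R$ to its value for $f^*$, then $(I-K(\lambda))^{-1}$ is uniformly bounded for $\operatorname{Re}\lambda\ge0$.
\end{corollary}

\section{Transport Estimates}

\begin{lemma}
\label{low}For $|\alpha|=n$ we have $|\partial^\alpha_{y,u}f|+|Y^\alpha f|\le C_n(1+t^{2-M+\kappa n})$.
\end{lemma}

\begin{proof}
Since $\partial_yt=-1/u$ and $\partial_ut=-(t+b)/u$, (\ref{phi}) shows that the derivatives of order $j\ge1$ of the coefficients in (\ref{eq1}) are $O_j(t^{1-M+\kappa j})$. So $g_n(t)=\max_{|\alpha|=n}\sup|\partial^\alpha_{y,u}f|$ satisfies
\[
g_n'\le C_n\sum_{j=1}^nt^{1-M+\kappa j}g_{n-j+1}.
\]
The coefficient of $g_n$ is integrable. By induction the other terms are $O_n(t^{1-M+\kappa n})$, and this exponent is not $-1$ because $\kappa$ is irrational. Gronwall's inequality and Lemma \ref{local} give the bound for $g_n$. The bound for $Y^\alpha f$ follows by the change of variables.
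\end{proof}

\begin{lemma}
\label{all}Let $X_n(t)=A_n(t)\max_{|\alpha|=n}\sup|Y^\alpha f(t)|$. If $t_*$ is large, independently of $M$ and $B$, then
\[
X_n(t)\lesssim\frac{t^{2-M}+t^{-\kappa n}}n\qquad\text{for all }n\ge1.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D=V(\partial_x+US+\phi QR)$ be the time derivative along particle trajectories. By (\ref{eq2}),
\begin{equation}
\mathcal DY^\alpha f=-V\sum_{0<\alpha'\le\alpha}\binom\alpha{\alpha'}\Big(Y^{\alpha'}U\,SY^{\alpha-\alpha'}f+Y^{\alpha'}(\phi Q)\,RY^{\alpha-\alpha'}f\Big). \label{comm}
\end{equation}

\textit{Step 1. Terms with $|\alpha'|=1$.} We have $-VSU=-t^{-1}Db+O(t^{-2})$. Also $RU$ is $O(t^{-2})$, and so are $S(\phi Q)$ and $R(\phi Q)$ by the last bound in (\ref{phi}). So these terms equal $-\alpha_1t^{-1}(Db)Y^\alpha f$, up to $O(nt^{-2}X_n/A_n)$.

Let $\tilde X_n\approx X_n$ be defined like $X_n$, with $Y^\alpha f$ multiplied by the bounded factor $\exp(\min(\alpha_1/t,1)b)$. The logarithmic derivative of this factor along $\mathcal D$ is $\min(\alpha_1/t,1)Db+O(nt^{-2})$. Moreover
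\[
-\frac{A_n'}{A_n}\ge\frac{\kappa n}t+\vartheta\Big(\frac nt-1\Big)_+.
\]
By (\ref{twist}), the total growth rate is at most
\[
\frac{A_n'}{A_n}-\Big(\frac{\alpha_1}t-1\Big)_+Db+\frac{Cn}{t^2}\le-\frac{\kappa n}t+\frac{Cn}{t^2}.
\]
Here $C$ depends only on the wave. We fix $t_*\ge2C/\kappa$.

\textit{Step 2. Terms with $j=|\alpha'|\ge2$.} Put $k=n-j+1$. By (\ref{symb}) and $L_i\ge i^2t^\kappa$, the terms containing $U$, multiplied by $A_n$, are
\[
\lesssim t^{-1}\sum_{k=1}^{n-1}(Ct^{-\kappa})^{n-k}\frac{k!}{n!}\,kX_k.
\]
By (\ref{A}), (\ref{phi}) and (\ref{symb}), $A_j|Y^{\alpha'}(\phi Q)|\lesssim t^{1-M}$. Also
\[
\frac{A_n}{A_jA_k}=L_1\prod_{i=2}^k\frac{L_i}{L_{j+i-1}}\le t^\kappa\Big(\frac{j!k!}{n!}\Big)^2.
\]
So the terms containing $\phi Q$, multiplied by $A_n$, are
\[
\lesssim t^{1-M+\kappa}\sum_{k=1}^{n-1}\frac{j!k!}{n!}\,kX_k.
\]
The term $k=1$ is $O(t^{1-M})$ by Lemma \ref{low}, and $\sum_{k=2}^{n-1}j!k!/n!\lesssim1/n$.

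\textit{Step 3. Induction.} Let $\kappa n\ge4M$, and suppose $kX_k\le C_1(t^{2-M}+t^{-\kappa k})$ for $k<n$. Then
\[
\tilde X_n'+\frac{\kappa n}{2t}\tilde X_n\le C\Big(1+\frac{C_1}n\Big)t^{1-M}.
\]
By Lemma \ref{local} and $\nu-\vartheta>\sigma$, we have $nX_n(t_*)\lesssim1$. Integration gives $nX_n\le C_2(1+C_1/n)t^{2-M}$, with $C_2$ independent of $n$ and $C_1$. This closes the induction when $n,C_1\ge2C_2$. The finitely many remaining $n$ are covered by Lemma \ref{low}, after enlarging $C_1$.
\end{proof}

\section{Field Estimates}\label{sfield}

Proposition \ref{improve} is trivial for bounded $t$. For large $t$, it follows from the two lemmas of this section.

\begin{lemma}
\label{high}For large $t$ and $n\ge t^{0.9}$, we have $A_n(|S^nE|+|S^nm|)\lesssim t^{-M-1/10}$.
\end{lemma}

\begin{proof}
Up to a term independent of $t$, the moment $\int v^if\,dv$ of each species equals
\[
\int V^i|V_u|(t+b)^{-1}(f-\mu(e))\,dy,
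\]
over an interval of length $O(t)$. Since $|S^k\mu(e)|\le C^{k+1}k!^\sigma$, Lemma \ref{all} and (\ref{symb}) give, for $i\le2$,
\[
A_k\Big|S^k\int v^if\,dv\Big|\lesssim\sum_{j=0}^k(Ct^{-\kappa})^j\frac{(k-j)!}{k!}\frac{t^{2-M}+t^{-\kappa(k-j)}}{k-j+1}\lesssim\frac{t^{2-M}+t^{-\kappa k}}{k+1}.
\]
Let $\mathsf j=\int\iota vf\,dv$ be the current. From (\ref{frame}),
\[
SE=-t(\mathsf j-\langle\mathsf j\rangle),\qquad Sm=-t\iint\big(\iota\zeta''v^2+\zeta'(E+\iota m)\big)f.
\]
We apply $S^{n-1}$, and use (\ref{A}) and (\ref{boot}) for the products. As $\kappa(n-1)\ge M$,
\[
A_n(|S^nE|+|S^nm|)\lesssim\frac t{L_n}\Big(\frac{t^{2-M}}n+t^{-M}\Big).
\]
Finally, $L_n\ge t^{0.9\nu}\ge t^{2.25}$ and $nL_n\ge t^{3.15}$.
\end{proof}

\begin{lemma}
\label{mid}For large $\tau\le T$ and $1\le n\le\tau^{0.9}$,
\[
|m(\tau)|+A_n(\tau)\big(\|S^nE(\tau)\|_\infty+|S^nm(\tau)|\big)\lesssim\tau^{-M-1}.
\]
\end{lemma}

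\begin{proof}
The proof has five steps. We work on $[\tau_0,\tau]$ with $\tau_0=\tau^{1-\kappa}$, and with orders $n\le2\tau^{0.9}\le\tau_0$. A quantity is \emph{negligible} if it is $O(\tau^{-1.4M})$. We use the fixed integers
\[
d=\lfloor0.9M/\kappa\rfloor,\qquad M_1=\lfloor0.6M/\kappa\rfloor,\qquad N=\lfloor0.4M/\kappa\rfloor
\]
and the decreasing weights
\[
w_n(t)=n!^{-\nu}\big(\tau^{-1}\ee^{1-t/\tau}\big)^{\kappa n}.
\]
They satisfy $w_n\le A_n$, $w_n(\tau)=A_n(\tau)$, $w_n(\tau_0)\le A_n(2\tau_0)$, and
\begin{equation}
\frac{w_n(t)}{w_n(s)}=\ee^{-\kappa n(t-s)/\tau},\qquad\Big(\frac{n!}{(n-j)!}\Big)^\nu\tau_0^{\kappa j}\frac{w_n}{w_{n-j}}\le(2\tau^{-\kappa^2})^j. \label{w}
\end{equation}
Let $\|k\|_*=\max_n\sup w_n|S^nk|$. This is an algebra norm up to a constant, since $w_n=\binom nj^{-\nu}w_jw_{n-j}$. By Lemma \ref{convert}, replacing $S$ by $\Gamma$ gives an equivalent norm, and taking moments is a bounded operation. By (\ref{phi}) and Lemma \ref{all}, for $i\le1$ and $|\alpha|\le2$,
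\begin{equation}
\|S^i\phi\|_*\lesssim\tau^{3i+1}\tau_0^{-M},\qquad\|Y^\alpha f\|_*\lesssim\tau^{3|\alpha|}. \label{star}
\end{equation}

\textit{Step 1. Decomposition of $f$.} Let $\chi=\chi_0(t/\tau_0)$, where $\chi_0\in G^2$ increases from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. We average $f$ along free trajectories:
\[
G(y,u)=\int_{\mathbf R}\chi'(t)f\,\frac{dx}{|V|}=F(u)+H(y,u),
\]
where $F$ is the mean of the periodic function $G$ in $y$. Outside $\{e\in J\}$ we put $G=F=\mu(e)$. On the support of $\chi'$, Lemma \ref{all} gives $|Y^\alpha f|\le C^{l+1}l!^\nu\tau_0^{\kappa(l-d)_+}$ for $|\alpha|=l$. Passing to $(y,u)$ by the analytic change of variables,
\begin{equation}
\|G\|_{C^l}\le C^{l+1}l!^\nu\tau_0^{\kappa(l-d)_+}\qquad\text{for all }l. \label{G}
\end{equation}
Lemma \ref{low} with $M=1000$, $B=1$ bounds $F$ in $C^4$. By (\ref{close}) and interpolation, $F$ is close to $\mu$ in $C^3$. We fix $\delta_1$, independently of $M$ and $B$, so that Corollary \ref{invert} applies.

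Let $r=f-G$, and let $\mathfrak s=-\phi QRf$ be the right side of (\ref{eq1}). Write $\int^x$ and $\int_x$ for the oriented integrals over the past and the future of a free trajectory. They commute with $\partial_y$ and $\partial_u$. Integration by parts in the definition of $G$ gives
\[
r=\int^x\chi\mathfrak s\,dx'-\int_x(1-\chi)\mathfrak s\,dx'.
\]
By (\ref{star}), $\|\partial^\alpha_{y,u}\mathfrak s\|_*\lesssim\tau^8\tau_0^{-M}$ for $|\alpha|\le1$. In the first integral we use that $w_n$ decreases. The second involves only times in $[\tau_0,2\tau_0]$, where the same bounds hold with the constant weight $w_n(\tau_0)$. Hence
\begin{equation}
\|r\|_*+\|d_ur\|_*\lesssim\tau^{10}\tau_0^{-M}. \label{r}
\end{equation}
For $t\ge2\tau_0$ we have $f=F+H+r_1+r_2+r_3$, where
\[
(r_1,r_2,r_3)=-\int^x\chi\phi u'\,(d_uF,d_uH,d_ur)\,dx'.
\]
The norm $\|r_3\|_*\lesssim\tau^{12}\tau_0^{-2M}$ is negligible. So are the moments of $H$. Indeed, Lemma \ref{convert} (ii), (iii), together with (\ref{G}) and (\ref{w}), gives
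\begin{equation}
w_n\Big|S^n\int v^iH\,dv\Big|\lesssim\tau_0^{-2M}w_nC^nn!^\nu\tau_0^{\kappa n}\lesssim\tau_0^{-2M}. \label{H}
\end{equation}

\textit{Step 2. The linear term.} Let
\[
\Psi=\Big(\chi(E-E(T)),\ \int_{\tau_0}^t\chi m\,ds,\ \chi m\Big),\qquad\|\Psi\|_*\lesssim\tau^2\tau_0^{-M}.
\]
Then $\chi\phi=\iota\Psi_1+\Psi_3$ and $\Psi_3=\partial_t\Psi_2$. Therefore $\mathcal Lr_1=K\Psi$, where $K$ now denotes the causal convolution with Laplace symbol $K(\lambda)$. By (\ref{law}),
\begin{equation}
S^n(I-K)\Psi=S^n\mathcal L(H+r_2+r_3)\qquad(t\ge2\tau_0,\ n\ge1). \label{volterra}
\end{equation}
Define, with $L^2$ norms in $t\in[\tau_0,\tau]$ and in $x$,
\[
\tn k_n=\|(t/\tau)^{M_1}w_nk\|_{L^2},\qquad\mathcal N=\max_{1\le n\le\tau^{0.9}}\tn{S^n\Psi}_n.
\]
We use two elementary facts. First, a symbol which is analytic in $\operatorname{Re}\lambda>0$, and bounded together with $M_1$ derivatives, defines a bounded causal operator on $L^2([1,\infty),t^{2M_1}dt)$. This follows from Plancherel's theorem. Second, a bound for a causal operator persists when the measure is multiplied by a nonincreasing function, because such a function is a superposition of the indicators $1_{t\le t'}$.

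By (\ref{G}), Lemma \ref{linear} (ii) applies with $\Omega=\tau_0^\kappa$. So in the norm $\tn\cdot_n$, the operators $K_j$, and $K_j/\lambda$ for $j\ge1$, are bounded by $C^{j+1}j!^\nu\tau_0^{\kappa j}$. By Corollary \ref{invert}, $(I-K)^{-1}$ is bounded. The Laplace transform turns $S$ into $-1-\lambda\partial_\lambda$, and hence
\[
S^nK\Psi=\sum_{j=0}^n\binom njK_jS^{n-j}\Psi.
\]
We write the last term as $(K_n/\lambda)(t^{-1}S\Psi)$. By (\ref{w}), the terms with $j\ge1$ have total norm $O(\tau^{-\kappa^2}\mathcal N)$.

The same bounds with $M_1$ replaced by $0$ give $\|w_nS^n(I-K)\Psi\|_{L^2}\lesssim\tau^3\tau_0^{-M}$. On $[\tau_0,2\tau_0]$ we have $(t/\tau)^{M_1}\lesssim\tau^{\kappa-0.6M}$, so this interval contributes a negligible amount. From (\ref{volterra}) and Step 1,
\begin{equation}
\tn{S^n\Psi}_n\lesssim\tau^{-\kappa^2}\mathcal N+\tn{S^n\mathcal Lr_2}_n+\tau^{-1.4M}. \label{absorb}
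\end{equation}

\textit{Step 3. Representation of the echo term.} The function $r_2$ is a sum of two terms $\partial H\int^xt\,a\chi\phi\,dx'$, with $\partial\in\{\partial_y,\partial_u\}$ and $a$ a symbol. To compute $S^n$ of its moments, we apply Lemma \ref{convert} (ii), then the Leibniz rule, and then Lemma \ref{convert} (i) under the integral. Suppose that the first and the last operation lower the order by $j_1$ and $j_3$, and that $j_2$ derivatives fall on $\partial H$. With $j=j_1+j_2+j_3$, the coefficient is at most $C^{j+1}n!/((n-j)!j_2!)$. By (\ref{G}),
\[
\|\Gamma^{j_2}\partial H\|_{C^{d-1}}\le C^{j_2+1}j_2!^\nu\tau_0^{\kappa j_2}.
\]
So, for each $0\le j\le n$, we obtain $O((j+1)^2)$ terms $\mathcal Bk_j$, where
\begin{align*}
\mathcal Bk(t,x)&=\int a(t,x,u)\tilde H(y,u)\int_{\tau_0}^ts\,a'(s,X(s),u)\,k(s,X(s))\,ds\,du,\\
k_j&=C^{j+1}\Big(\frac{n!}{(n-j)!}\Big)^\nu\tau_0^{\kappa j}S^{n-j}(\chi\phi).
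\end{align*}
Here $y=\theta(x,u)-ut$, and $X(s)$ is the position on the free trajectory $(y,u)$. The symbols $a,a'$ have norm at most $1$. The function $\tilde H$ has mean zero in $y$, and $\|\tilde H\|_{C^{d-1}}\le1$. By (\ref{w}) and (\ref{star}), for $i\le N$,
\begin{equation}
w_n|S^ik_j|\lesssim(C\tau^{-\kappa^2})^j(n^\nu\tau^\kappa)^i\,\tau\tau_0^{-M}. \label{kj}
\end{equation}
Also $\tn{k_j}_n\lesssim(C\tau^{-\kappa^2})^j\mathcal N$ for $j<n$. The geometric factor makes all sums over $j$ converge.

\textit{Step 4. Estimate of the echo term.} We claim that
\begin{equation}
\tn{S^n\mathcal Lr_2}_n\lesssim\tau^{-\kappa}\mathcal N+\tau^{-1.4M}. \label{echo}
\end{equation}

\textit{Case 1: $n\le\tau^{1/2+4\kappa}$.} We replace $s$ by the distance $\ell=|x-X(s)|\lesssim\tau$, so that $s=t-\mathcal T$ with $\mathcal T$ as in (\ref{travel}). Then
\[
\mathcal Bk_j=\int d\ell\int\tilde H\mathcal A\,du,\qquad\mathcal A=a\,s\,\big(|V|^{-1}a'k_j\big)(s,x\mp\ell,u).
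\]
The amplitude is smooth in $u$, since $k_j$ vanishes for $s\le\tau_0$. At fixed $(t,x,\ell)$ we have $t-s\approx\ell$, and the $u$-derivatives of $s$ are $O(\ell)$. So each derivative falling on $k_j$ costs $O(\ell/\tau_0)S$. By (\ref{w}) and (\ref{kj}), for some $c_1>0$,
\begin{align*}
w_n(t)\|\mathcal A\|_{C^N}&\lesssim(C\tau^{-\kappa^2})^j\tau^2\tau_0^{-M}\ee^{-c_1n\ell/\tau}\big(1+\ell n^\nu\tau^\kappa/\tau_0\big)^N\\
&\lesssim(C\tau^{-\kappa^2})^j\tau^2\tau_0^{-M}\big(n^{\nu-1}\tau^{2\kappa}\big)^N.
\end{align*}
Lemma \ref{convert} (iii) gains $\tau_0^{-N}$. By (\ref{param}), $n^{\nu-1}\tau^{2\kappa}/\tau_0\le\tau^{-2\kappa}$. Since $2\kappa N\ge0.8M-1$, the result is negligible.

\textit{Case 2: $n>\tau^{1/2+4\kappa}$.} The term $j=n$ is negligible by (\ref{kj}). With $a''=a'\theta_x$, we have
\[
\mathcal Bk(t)=\Big[\Theta_a\Big(\tilde H\,\Theta_{a''}^*(s1_{s<t}k)\Big)\Big](t).
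\]
Let $l_0=\tau^{1/2+\kappa}$. We split $\Theta^*_{a''}(\cdots)$ into its Fourier modes in $y$ with $|l|\le l_0$ and with $|l|>l_0$.

The low modes give an operator from $(s,x')$ to $(t,x)$ with kernel
\[
\frac s{2\pi}\sum_{|l|\le l_0}\int a\,\tilde H(y,u)\,a''(s,x',u)\,\ee^{il(\theta(x,u)-\theta(x',u)-u(t-s))}du.
\]
By Lemma \ref{convert} (iii), this is $O\big(\tau l_0(l_0(1+t-s)/\tau_0)^N\big)$. After multiplication by $w_n(t)/w_n(s)$, it is
\[
\lesssim\tau^2\Big(\frac{l_0\tau}{n\tau_0}\Big)^N\le\tau^{2-2\kappa N}.
\]
By (\ref{kj}), the low modes are negligible.

For the high modes, we may discard the modes $|l|>l_0/2$ of $\tilde H$. Their sum is $O(l_0^{3-d})$ pointwise, and so gives a negligible contribution. Let $\mathcal B^\sharp$ be the remaining operator. In it, $\Theta_a$ acts only on modes $|l|>l_0/2$. Restrict its input to a time interval, and its output to a later one. Then $1_{s<t}$ disappears, and Lemma \ref{average} and its dual bound the norm from $L^2_tL^2_x$ to $L^2_tH^{-1}_x$ by
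\[
C\tau\,l_0^{-3/2}l_0^{-1/2}(\log\tau)^4=C\tau^{-2\kappa}(\log\tau)^4.
\]
As in \cite{ck}, decompose the triangle $\{s<t\}$ into dyadic squares. The squares of one generation have disjoint projections, so each generation obeys the same bound. After $O(\log\tau)$ generations, the remainder lies in $\{t-s\le\tau^{-9}\}$. For fixed $s,t$ the operator has norm $O(\tau)$ on $L^2_x$, so the remainder has norm $O(\tau^{-8})$. Thus $\|\mathcal B^\sharp\|\lesssim\tau^{-\kappa}$.

The weight $(t/\tau)^{M_1}w_n$ is nonincreasing, because $\kappa n/\tau\ge M_1/\tau_0$. Since $\mathcal B^\sharp$ is causal, its bound persists with this weight. Recalling that $\mathcal L$ is controlled by the $H^{-1}$ norms of the moments, we obtain (\ref{echo}).

\textit{Step 5. Pointwise bound.} By (\ref{absorb}) and (\ref{echo}), $\mathcal N\lesssim\tau^{-1.4M}$. On $[\tau-1,\tau]$ the weight is comparable to $A_n(\tau)$. So there $k=A_n(\tau)S^n\Psi$ has $L^2$ norm $O(\tau^{-1.4M})$. The bound for $\|\Psi\|_*$ gives $\partial_tk=O(\tau^{-0.9M})$. Since $\partial_xS^nE=S^n\int\iota(H+r)dv$, the same holds for $\partial_xk$ by (\ref{r}) and (\ref{H}). In two variables,
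\[
\|k\|_\infty\lesssim\|k\|_{L^2}+\|k\|_{L^2}^{1/2}\|\nabla k\|_\infty^{1/2}\lesssim\tau^{-1.15M}.
\]
This bounds $S^nE$ and $S^nm$ at time $\tau$, and also $m=\tau^{-1}S\Psi_2$.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{local} and (\ref{A}), on a bounded time interval the $n$-th term in $\mathcal E$ is at most $C^{n+1}n!^{\sigma+\vartheta-\nu}$, which tends to $0$. So $\mathcal E$ is continuous, and it tends to $0$ locally uniformly as $\delta_0\to0$.

Let $C$ be the constant of Proposition \ref{improve} for $M=1000$ and $B=1$. Given $\delta\le\delta_1$, choose $T_0>t_*$ with $CT_0^{-1/10}\le\delta/2$. Then choose $\delta_0\le\delta$ so that $\mathcal E\le\frac\delta2t^{-1000}$ on $[t_*,T_0]$. If $\mathcal E\le\delta t^{-1000}$ on $[t_*,T]$, the proposition shows that $\mathcal E\le\frac\delta2t^{-1000}$ there. By continuity this bound holds for all time. Repeated use of the proposition gives $\mathcal E=O(t^{-M})$ for every $M$.

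So $m\to0$, and $E$ converges to a Lipschitz function $E^\infty$, faster than any power. We now use the action-angle variables with $T=\infty$. This is legitimate in Lemma \ref{low} and Lemma \ref{convert} (iii), which use no $x$-derivatives of symbols. By Lemma \ref{low}, every $\partial^\alpha_{y,u}f$ is bounded. By (\ref{eq1}), its $x$-derivative is $O(t^{-N})$ for all $N$. Hence
\[
f=G^\infty(y,u)+O(t^{-N})
\]
with $G^\infty$ smooth. Let $f^\infty$ be the mean of $G^\infty$ in $y$. By Lemma \ref{convert} (iii), $f(t)\rightharpoonup f^\infty$ and $\rho=\rho^\infty+O(t^{-N})$, where $\rho^\infty=n_0+\int\iota f^\infty dv$. Thus $E^\infty_x=\rho^\infty$, and $f^\infty$ is a flat BGK wave. Its potential is nonconstant by (\ref{close}), and smooth because it solves an equation of the form (\ref{ode}). The function $G^\infty(\theta-ut,u)$ is a smooth function transported by $\Phi_t$.

Since $\xi''=-m$, there are $c,x_0=O(\delta)$ such that $\xi-x_0-c(t-t_*)$ and $\xi'-c$ are $O(t^{-N})$. The gradient of $G^\infty(\theta-ut,u)$ in $(x,v)$ is $O(t)$. So these estimates persist in the frame of constant speed $c$. This proves (ii).

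The constants above are uniform in the data, so $\|\tilde\rho-\rho^\infty\|_\infty\le Ct^{-10}$. By (\ref{close}) and the bounded support, $\tilde f-f^*$, $\tilde\rho-\rho^*$ and $\rho^\infty-\rho^*$ are uniformly $O(\delta)$. Hence $t^5\|\tilde\rho-\rho^\infty\|_\infty=O(\delta^{1/2})$. Taking $\delta$ small and shifting $t_*$ back to $0$ gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $\varepsilon=\|\beta\|_\infty$. As $\varepsilon\to0$ we have $\gamma\to1$, so $\sigma<2+\gamma$ for small $\varepsilon$. Rescale each wave to the period $2\pi$, and let $\Delta_\varepsilon$ be its determinant. The potentials tend to $0$, and the profiles tend to $k_0^{-2}\mu$. By Lemma \ref{linear} (i), $\Delta_\varepsilon\to\Delta_0$ locally uniformly, both in $\operatorname{Re}\lambda\ge0$ and in a disc about $0$. For the homogeneous state the Fourier modes decouple, and
\[
\Delta_0(\lambda)=\prod_{j\ge1}d_j(\lambda)\overline{d_j(\bar\lambda)},\qquad d_j(\lambda)=1-\frac{Z(i\lambda/j)}{j^2k_0^2}.
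\]
By (\ref{homog}), $\lambda^{-2}\Delta_0$ has no zeros in $\operatorname{Re}\lambda\ge0$. By Lemma \ref{linear} (iii), $\lambda^{-2}\Delta_\varepsilon$ is analytic near $0$. By the maximum principle, it converges to $\lambda^{-2}\Delta_0$ there too. So for small $\varepsilon$ it has no zeros in a given compact part of the half plane. Large $|\lambda|$ are covered by Lemma \ref{linear} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{trapped}]
The frequency $\omega(e)$ of the trapped electrons tends to $0$ at the separatrix. So there is a closed annulus of trapped orbits on which $\omega'\ne0$. We take $g=g_1+g_2$ in the electron component. Here $0\le g_1\not\equiv0$ is supported in a small disc inside the annulus. The function $g_2$ has the opposite mass, and is supported in $\Sigma\cap\{f^*>0\}$.

Suppose that (i) holds with a small $\eta$. Then the potential $W$ of $\rho^\infty$ is $O(\eta)$-close to $\iota\beta$ in $C^2$, so the annulus persists with $\omega'\ne0$. Moreover $\|\tilde E-E^\infty\|_{C^1}\le C\eta(1+t)^{-5}$. On the annulus and on the untrapped region, we use the energy $e$ and the variable $y=\theta-\omega(e)t$, where $\theta$ is the angle variable of $W$. In these variables the particle velocities are at most $C\eta(1+t)^{-4}$, with Lipschitz constants $O(t^{-3})$. Therefore
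\[
\tilde f=G(y,e)+O(t^{-3})
\]
with $G$ Lipschitz, and $\tilde f$ stays locally constant outside these regions. The bump $g_1$ moves by $O(\eta)$ in $(y,e)$. So if $\eta$ is small, independently of $\delta$, there is a trapped energy $e_2$ such that $G(\cdot,e_2)$ is not constant.

Let $x$ be a turning point of this orbit, so that $e=e_2+v^2/2$ above $x$. One integration by parts, as in Lemma \ref{convert} (iii), shows that the untrapped region contributes a constant plus $O(t^{-1})$ to $\tilde\rho(t,x)$. Let $H$ be $G$ minus its mean in $y$. Up to a constant and a sign, the annulus contributes
\[
I(t)=\int H\big(\theta(x,v)-\omega(e)t,e\big)dv+O(t^{-3}).
\]
For $L$ large and $|v|\ge Lt^{-1/2}$, we have $|\partial_vy|\gtrsim|v|t$ and $|\partial_v^2y|\lesssim t$. One integration by parts bounds this part by $O(L^{-1}t^{-1/2}+t^{-1})$. In the rest we substitute $v=t^{-1/2}z$. Letting $t\to\infty$ and then $L\to\infty$,
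\[
t^{1/2}I(t)-\mathcal J\big(\theta(x,0)-\omega(e_2)t\big)\to0,\qquad\mathcal J(y)=\int_{\mathbf R}H\Big(y-\frac{\omega'(e_2)z^2}2,e_2\Big)dz.
\]
The last integral converges uniformly as an improper integral. The Fourier coefficients of $\mathcal J$ are those of $H(\cdot,e_2)$ multiplied by nonzero Fresnel integrals. So $\mathcal J$ is a nonconstant periodic function, and $\tilde\rho(t,x)$ oscillates with amplitude of order $t^{-1/2}$. This contradicts (i).
\end{proof}

\section{Examples}

1. We construct profiles satisfying (\ref{homog}), with any prescribed value $n_1\ge0$ on the trapped region. Let $g\in G^\sigma$ be positive on $(v_0,v_0+1)$ and zero elsewhere, and let $Z_g(w)=\int g(v)(v-w)^{-1}dv$. Then $\operatorname{Im}Z_g>0$ in the upper half plane and on $(v_0,v_0+1)$. On $[v_0+1,\infty)$, $Z_g$ is negative. On $(-\infty,v_0]$, it is positive with positive derivative. Translate $g$ so that $v_0>0$ is small enough for $Z_g(v_0)<4Z_g(0)$. Then $Z_g$ satisfies (\ref{homog}).

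Choose $\varphi\in G^\sigma$ equal to $0$ near $-\infty$, to $n_1$ near $0$, and to $-\int g$ near $+\infty$. We require $\varphi\ge0$ on $(-\infty,0]$ and $\varphi\ge-\int g$ everywhere. For large $L$,
\[
f_0(v)=\int_{-\infty}^vg+\varphi(v/L)
\]
is nonnegative, compactly supported, and equal to $n_1$ near $0$. Moreover $Z=Z_g+O(L^{-1})$ uniformly, also in a complex disc about $0$. So $Z$ is injective near $0$, with $Z'(0)\ne0$. Away from $0$, it stays at a positive distance from the values $j^2Z(0)$. Thus (\ref{homog}) holds. For fixed ions we take $n_0=\int f_0$. For two species we give each the profile $f_0/2$, after replacing $n_1$ by $2n_1$. By Theorem \ref{small}, nonlinearly stable BGK waves exist in both cases.

\medskip
2. The support condition in (\ref{data}) allows all small Gevrey rearrangements of the wave. Let $f^{in}=f^*\circ\Xi$, where $\Xi$ is area preserving and close to the identity in $G^\sigma$. Since $f^*$ is locally constant outside $\Sigma$, (\ref{data}) holds after a slight enlargement of $\Sigma$. This includes the states produced by a weak Gevrey external field acting for a finite time.

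\medskip
3. Some questions remain. We have verified (\ref{penrose}) only for small waves, and we have not treated profiles with unbounded support. The restriction $\nu<3$ comes from the echoes, as in \cite{bmm}. The further loss $1-\gamma$ in Theorem \ref{main} enters only through (\ref{twist}), and we do not know whether it is necessary.

\end{document}
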